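# Non-geometric sections of arithmetic fundamental groups and wild inertia

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a proper hyperbolic curve over a $p$-adic local field. We give a necessary and sufficient condition, read off from the special fibre of a regular model, for the splitting of the largest quotient of $\pi_1(X)$ whose geometric wild inertia groups are abelian. This quotient dominates Saïdi's étale-by-geometrically abelian quotients, and when it splits they all have a continuum of non-geometric sections. The word "abelian" is optimal: once a single non-abelian $p$-group is also allowed as wild inertia, every section arises from a unique rational point.

## §0. Introduction/Statement of the Main Results

The $p$-adic section conjecture identifies the rational points of a proper hyperbolic curve over a $p$-adic local field with the conjugacy classes of sections of its arithmetic fundamental group. A proof was recently given in the preprint [OpenAI]. This paper concerns the question, raised in [Saïdi], of *which quotients of the fundamental group still have this property*.

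Non-geometric sections are known, for suitable curves, in several quotients. Hoshi found some in the geometrically pro-$p$ quotient (cf. [Hoshi]). Saïdi found some in the geometrically prime-to-$p$ quotient (cf. [Saïdi1]), and in certain geometrically pro-nilpotent by abelian quotients (cf. [Saïdi2]).

Our starting point is Theorem A of [Saïdi]. It asserts that the *étale-by-geometrically abelian* quotient relative to a regular model splits if the special fibre has a component which is reduced, geometrically irreducible and geometrically unibranch, and whose normalisation is hyperbolic. We prove the splitting of a larger quotient, which does not depend on a model, under a weaker hypothesis. We show that this hypothesis is *necessary*, that it always yields non-geometric sections, and that the condition defining the quotient *cannot be relaxed*.

We now fix notation. Let $k/\mathbb Q_p$ be a finite extension, with ring of integers $\mathcal O_k$, uniformiser $\varpi$ and residue field $F$. Let $X$ be a proper, smooth, geometrically connected curve over $k$ of genus $g\ge2$, with function field $K$ and jacobian $J$. Fix algebraic closures $\overline k\subset\overline K$, and put $\overline X=X\times_k\overline k$. We write $G_L$ for the absolute Galois group of a field $L$. Commutator subgroups and normal closures are understood to be closed. There are surjections
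$$G_K\twoheadrightarrow\pi_1(X)\twoheadrightarrow G_k .$$
If $\Pi$ is a quotient of $\pi_1(X)$ over $G_k$, a **section** of $\Pi$ is a continuous splitting of $\Pi\to G_k$. Conjugacy of sections means conjugacy under $\operatorname{Ker}(\Pi\to G_k)$. A section is **geometric** if it arises from a point of $X(k)$.

Write $\Pi^{(\mathrm{ab})}$ for the quotient of $\pi_1(X)$ by the commutator subgroup of $\pi_1(\overline X)$. For a proper flat model $\mathcal X$ of $X$ over $\mathcal O_k$, the étale-by-geometrically abelian quotient is
$$\Pi^{(\mathrm{et,ab})}_{\mathcal X}=\pi_1(X)/[I,I],\qquad I=\operatorname{Ker}\big(\pi_1(\overline X)\to\pi_1(\mathcal X)\big).$$

A **norm** is a non-archimedean absolute value extending that of $k$. For a norm $v$ on $\overline K$, let $D_v\subset G_K$ be its decomposition group. Let $P_v$ be the wild inertia subgroup of $D_v\cap G_{K\overline k}$. It is a pro-$p$ group, which we call the **geometric wild inertia group** of $v$.

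Throughout, $\mathcal C$ denotes a class of finite $p$-groups which is closed under subgroups, quotients and finite products, and which contains the class $\mathrm{Ab}$ of all finite abelian $p$-groups. Let
$$G_K^{\mathcal C}\twoheadrightarrow\Pi^{\mathcal C}$$
be the largest quotients of $G_K$ and of $\pi_1(X)$ in which the image of every $P_v$ is pro-$\mathcal C$. If $\mathcal C$ consists of all finite $p$-groups, then $\Pi^{\mathcal C}=\pi_1(X)$. For $\mathcal C=\mathrm{Ab}$ we write $\Pi^{\mathrm{wab}}$, and call this the **wildly abelian** quotient.

An étale cover of a proper model is unramified at every norm, so each $P_v$ maps into $I$. Hence, for every proper flat model $\mathcal X$, we have
$$\pi_1(X)\twoheadrightarrow\Pi^{\mathrm{wab}}\twoheadrightarrow\Pi^{(\mathrm{et,ab})}_{\mathcal X}\twoheadrightarrow\Pi^{(\mathrm{ab})}.\tag{0.1}$$
The group $\Pi^{\mathrm{wab}}$ also accounts for all étale Galois covers of $\overline X$ whose group has abelian Sylow $p$-subgroups.

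An **snc model** is a regular proper flat model whose reduced special fibre is a strict normal crossings divisor. Every proper flat model is dominated by an snc model.

**Definition 0.1.** An snc model $\mathcal X$ satisfies **condition $(\dagger)$** if its special fibre $\mathcal X_s$ contains at least one of the following.

(a) A geometrically irreducible component of multiplicity $1$.

(b) An $F$-rational point at which two components of coprime multiplicities meet.

**Remark 0.2.** (i) If $X(k)\ne\emptyset$, then (a) holds, since a rational point specialises to a smooth $F$-point of $\mathcal X_s$ (cf. [Liu], Corollary 9.1.32). A smooth model also satisfies (a).

(ii) If $\mathcal X_s$ is reduced, then $(\dagger)$ says exactly that some component is geometrically irreducible.

Our main result is the following.

**Theorem A.** *Let $\mathcal X$ be any snc model of $X$. The following are equivalent.*

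*(i) The model $\mathcal X$ satisfies $(\dagger)$.*

*(ii) The projection $\Pi^{\mathrm{wab}}\to G_k$ splits.*

*(iii) There is a norm $v$, centred at the generic point of a component of $\mathcal X_s$, such that the quotient of $G_K$ by the normal closure of $[P_v,P_v]$ splits over $G_k$.*

*(iv) Every quotient $\Pi$ with $\Pi^{\mathrm{wab}}\twoheadrightarrow\Pi\twoheadrightarrow\Pi^{(\mathrm{ab})}$ has $2^{\aleph_0}$ conjugacy classes of non-geometric sections.*

The next statement is a corollary. It strengthens Theorem A of [Saïdi], and replaces the examples in Theorems B and C of loc. cit. by a general assertion.

**Theorem B.** *Suppose that the special fibre of some proper flat model of $X$ has a geometrically irreducible component at whose generic point it is reduced. Then, for every proper flat model $\mathcal X$, the group $\Pi^{(\mathrm{et,ab})}_{\mathcal X}$ has $2^{\aleph_0}$ conjugacy classes of non-geometric sections.*

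*In particular, for arbitrary $X$ and $\mathcal X$, if $\Pi^{(\mathrm{et,ab})}_{\mathcal X}$ has a section, then it has a non-geometric one.*

*Proof.* The given model is regular at the generic point of the given component. Any snc model dominating it therefore satisfies (a), and we apply Theorem A and (0.1). For the last assertion, use Remark 0.2 (i) if $X(k)\neq\emptyset$. If $X(k)=\emptyset$, every section is non-geometric. $\square$

Finally, $\mathrm{Ab}$ cannot be replaced by any larger class, for any curve.

**Theorem C.** *If $\mathcal C$ contains a non-abelian group, then $X(k)$ maps bijectively onto the set of conjugacy classes of sections of $\Pi^{\mathcal C}$.*

Thus *the section conjecture for $\Pi^{\mathcal C}$ fails if and only if $\mathcal C=\mathrm{Ab}$ and $(\dagger)$ holds*. We do not claim that $(\dagger)$ is necessary for the splitting of the smaller group $\Pi^{(\mathrm{et,ab})}_{\mathcal X}$.

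When $\mathcal C$ is the class of all $p$-groups, Theorem C is the theorem of [OpenAI]. The proof there has three steps. A section is localised at a valuation, by [Pop-Stix]. It is then lifted to $G_K$ by a two-stage patching argument, based on the resolution of nonsingularities of [Mochizuki-Tsujimura]. Finally, the birational theorem of [Koenigsmann] is applied.

Our proofs of Theorem C and of the necessity of $(\dagger)$ have the same outline. However, the results just quoted concern the full groups and do not bound the wild inertia of the auxiliary covers. We therefore prove the versions that we need, and use none of them as input. Further attributions are given where the ideas occur.

## §1. Group-theoretic sections attached to a component of the special fibre

In this section we construct the sections in Theorem A. For a norm $v$, let $H_v$ be the fixed field of $D_v$, which is a henselisation of $K$. The superscripts $\mathrm{nr}$ and $\mathrm t$ denote maximal unramified and maximal tamely ramified extensions. Thus $P_v$ is the absolute Galois group of $H_v^{\mathrm t}\overline k$.

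For a prime $q$, let $\chi_q$ be an unramified character of $G_k$ of order $q$. The cyclic algebra $\alpha_q=(\chi_q,\varpi)$ generates $\operatorname{Br}(k)[q]$. For a field $M\supset k$, the map $\operatorname{Br}(k)\to\operatorname{Br}(M)$ is therefore injective if and only if it kills no $\alpha_q$. We use the following criterion.

**(1.1)** *Let $M$ be henselian for a valuation, of any rank, extending that of $k$. Suppose that $k$ is algebraically closed in $M$, and that the value of $\varpi$ is not divisible by $q$ in the value group. Then $\alpha_q\neq0$ in $\operatorname{Br}(M)$.*

Indeed, $\chi_q$ defines an unramified extension of $M$ of degree $q$, and the value of any norm from it is divisible by $q$.

The next lemma is a known consequence of local duality (compare [Harari-Szamuely] and [Esnault-Wittenberg]). The limit argument is that of [Saïdi], Proposition 1.5.

**Lemma 1.1.** *Let $1\to N\to E\to G_k\to1$ be an exact sequence of profinite groups. Then $E/[N,N]\to G_k$ splits if and only if $H^2(G_k,\mu_n)\to H^2(E,\mu_n)$ is injective for all $n$. The same holds with $N^{\mathrm{ab}}$ replaced by its maximal pro-$\ell$ quotient, and $n$ restricted to powers of $\ell$.*

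*Proof.* Let $\epsilon\in H^2(G_k,N^{\mathrm{ab}})$ be the extension class. By the five-term exact sequence, the kernel in question consists of the classes $\varphi_*\epsilon$ with $\varphi\in\operatorname{Hom}_{G_k}(N^{\mathrm{ab}},\mu_n)$. This proves necessity.

Conversely, suppose that all these classes vanish. By Tate duality, $\epsilon$ vanishes in $H^2(G_k,A)$ for every finite quotient module $A$ of $N^{\mathrm{ab}}$. The splittings of the extension by $A$ then form a non-empty finite set, and the inverse limit of these sets is non-empty. The pro-$\ell$ case is identical. $\square$

**Proposition 1.2.** *Suppose that the snc model $\mathcal X$ satisfies $(\dagger)$. There exist a component $C$ of $\mathcal X_s$ of multiplicity $m$ prime to $p$, a norm $v$ centred at its generic point, and a field $H_v\subset M\subset H_v^{\mathrm t}$, such that:*

*(i) $k$ is algebraically closed in $M$, and $G_{M\overline k}=P_v$;*

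*(ii) $\operatorname{Br}(k)\to\operatorname{Br}(M)$ is injective.*

*In particular, $G_M/[P_v,P_v]\to G_k$ splits.*

*Proof.* The last assertion follows from (i), (ii) and Lemma 1.1. We write $H=H_v$.

In case (a), let $C$ be the given component. Lift the Frobenius of $F$ to $G_{F(C)}=\operatorname{Gal}(H^{\mathrm{nr}}/H)$, and let $M$ be the fixed field of the lift. Then $\operatorname{Gal}(H^{\mathrm{nr}}/M)\cong G_F$, and $\varpi$ is a uniformiser of $M$. Hence $k$ is algebraically closed in $M$ and $Mk^{\mathrm t}=H^{\mathrm t}$. This gives (i), and (1.1) gives (ii).

In case (b), let $C$ and $C'$ meet at the $F$-point $\xi$, with coprime multiplicities $m$ and $m'$. We may suppose that $p\nmid m$. Let $w$ be the rank two valuation of $K$ composed of $\operatorname{ord}_C$ and $\operatorname{ord}_\xi$. Its residue field is $F$, and $w(\varpi)=(m,m')$ is primitive in the value group $\mathbb Z^2$. Choose $t\in K$ such that $w(\varpi),w(t)$ is a basis.

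Let $H_1\subset H^{\mathrm t}$ be obtained from the henselisation of $K$ at $w$, which contains $H$, by adjoining compatible roots $t^{1/n}$ for all $n$ prime to $p$. For $w$, the field $H_1$ has residue field $F$ and value group $\mathbb Zw(\varpi)\oplus\mathbb Z_{(p)}w(t)$. Thus $k$ is algebraically closed in $H_1$, and no $\alpha_q$ vanishes over $H_1$, by (1.1).

The field $H_1k^{\mathrm t}$ has residue field $\overline F$ and value group $\mathbb Z_{(p)}^2$, so its absolute Galois group is pro-$p$. Therefore
$$\operatorname{Gal}(H^{\mathrm t}/H_1)\to\operatorname{Gal}(k^{\mathrm t}/k)$$
is surjective with pro-$p$ kernel. It splits, because the target has $p$-cohomological dimension $1$. Let $M$ be the fixed field of a splitting.

Then $Mk^{\mathrm t}=H^{\mathrm t}$ and $M\cap k^{\mathrm t}=k$. Since $p\nmid m$, the ramification index of $M/k$ for $v$ is prime to $p$. It follows that $M\cap\overline k=k$, which gives (i). It also follows, by (1.1), that $\alpha_p\ne0$ over $M$. For $q\neq p$, the class $\alpha_q$ survives because the finite subextensions of $M/H_1$ have $p$-power degree. $\square$

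**Proposition 1.3.** *In the situation of Proposition 1.2, the sections of $G_M/[P_v,P_v]$ induce at least $2^{\aleph_0}$ conjugacy classes of non-geometric sections of $\Pi^{(\mathrm{ab})}$.*

*Proof.* The classes of sections of $\Pi^{(\mathrm{ab})}$ form a torsor under the profinite group $H^1(G_k,TJ)$, where $TJ$ is the full Tate module. The induced classes form one orbit under the closed subgroup
$$S=\operatorname{Im}\big(H^1(G_k,P_v^{\mathrm{ab}})\to H^1(G_k,T_pJ)\big).$$

It suffices to show that $S$ is infinite. Indeed, suppose that the whole orbit were geometric, and let $a\in X(k)$ give one of its members. The Kummer map $J(k)\to H^1(G_k,TJ)$ is injective, so $S$ would be an infinite subgroup of $J(k)$ contained in the curve $X-a$. This is impossible for $g\ge2$. The geometric classes form a closed set, since $X(k)$ is compact. The non-geometric members of the orbit thus form a non-empty open subset of it, and this has cardinality at least $2^{\aleph_0}$.

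*Step 1: duality.* By Tate duality, $S$ is the annihilator of the kernel of
$$H^1\big(G_k,H^1(\overline X,\mu_{p^\infty})\big)\to H^1\big(G_k,H^1(P_v,\mu_{p^\infty})\big).$$
Let $\gamma$ lie in this kernel. Since $H^3(G_k,\mu_{p^\infty})=0$, the Hochschild–Serre spectral sequence lifts $\gamma$ to a class in $H^2(X,\mu_{p^\infty})$. The restriction of this class to $M$ comes from $H^2(G_k,\mu_{p^\infty})$, so we may choose the lift to vanish over $M$. Let $\beta\in\operatorname{Br}(X)$ be its image.

For a divisor $z$ of degree $0$ on $X$, the pairing of $\gamma$ with the Kummer class of $z$ is, up to sign, the Brauer pairing $\langle\beta,z\rangle$ (cf. [Lichtenbaum]). The map $J(k)\to H^1(G_k,T_pJ)$ has finite kernel. So it suffices to find infinitely many divisor classes of degree $0$ which are orthogonal to every $p$-primary $\beta\in\operatorname{Br}(X)$ vanishing over $M$.

*Step 2: such a $\beta$ is constant on almost all residue classes of $C$.* Let $C^\circ$ be the complement in $C$ of the other components. The class $\beta$ vanishes over $H_v^{\mathrm t}$, and hence over $H_v^{\mathrm{nr}}$, being $p$-primary. It therefore vanishes on the generic fibre of an étale $\mathcal X$-scheme whose image contains a dense open subset $U\subset C^\circ$.

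Let $c\in U$ be a closed point, $R$ the henselian local ring of $\mathcal X$ at $c$, and $\tau\in R$ an equation of $C$. Then $\beta$ vanishes on $R'[1/p]$ for some finite étale local $R$-algebra $R'$. The extension $R'/R$ is cyclic and comes from an unramified extension of constants. We have
$$\operatorname{Pic}(R'[1/p])=0,\qquad R'[1/p]^\times=R'^\times\times\tau^{\mathbb Z},\qquad\operatorname{Br}(R)=0.$$
Hence $\beta=(\chi,\tau)$ on $R[1/p]$, for a character $\chi$ of $\operatorname{Gal}(R'/R)$. Thus $m\beta=(\chi,\varpi)$ comes from $\operatorname{Br}(k)$ on $R[1/p]$. As $p\nmid m$, the class $\beta$ is orthogonal to every divisor of degree $0$ whose support specialises to $c$.

*Step 3: moving divisors.* Contract all components other than $C$ (cf. [Liu], Theorem 8.3.36). This gives a projective model $\mathcal X'$ with irreducible special fibre, which agrees with $\mathcal X$ along $C^\circ$.

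Fix a closed point $b$ of $X$ specialising into $C^\circ$, with residue field $k'$. For $b'\in X(k')$ close enough to $b$, the closures of $b$ and $b'$ are Cartier divisors with the same restriction to $\mathcal X'_s$. So $z=[b']-[b]$ extends to a line bundle $\mathcal L$ on $\mathcal X'$ which is trivial on $\mathcal X'_s$. These divisors $z$ give infinitely many classes in $J(k)$. Indeed, the analytic map $b'\mapsto\operatorname{Tr}_{k'/k}(b'-b)$ has non-zero derivative, because the trace does not vanish on a $k'$-line in $\operatorname{Lie}(J)\otimes k'$.

Given $\beta$, choose a horizontal prime divisor $D$ through a closed point $c\in U$. It is ample on $\mathcal X'$. For large $n$, the canonical section of $\mathcal O(nD)|_{\mathcal X'_s}\cong\mathcal L(nD)|_{\mathcal X'_s}$ lifts to a section of $\mathcal L(nD)$. The divisor $D'$ of this lift meets the special fibre only at $c$, and $z\sim D'-nD$ on $X$. By Step 2, $\langle\beta,z\rangle=0$. $\square$

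## §2. Étale covers with abelian wild inertia above a small disc

Let $\Omega$ be the completion of $\overline k$. For a curve $Y$ over a subfield of $\Omega$, we write $Y^{\mathrm{an}}$ for the Berkovich curve of $Y_\Omega$. A *cover* of a smooth proper $\overline k$-curve is a finite flat surjective morphism from a smooth curve. It may be branched or disconnected.

A cover $T\to\overline X$ is a **$\mathcal C$-cover** if every $P_v$ acts on its geometric generic fibre through a group in $\mathcal C$. It is **tame** if every $P_v$ acts trivially. We use the same words for covers of other curves.

The norms on $K\overline k$ are the points $x\in X^{\mathrm{an}}\setminus X(\overline k)$. If $v$ lies above $x$, then $D_v\cap G_{K\overline k}$ is the absolute Galois group of the completed residue field $\mathcal H(x)$. Since $\mathcal C$ is closed under products and subgroups, being a $\mathcal C$-cover can be checked orbit by orbit, and hence *locally on $T^{\mathrm{an}}$*. The following facts are immediate.

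- Subcovers, composita and Galois closures of $\mathcal C$-covers are $\mathcal C$-covers.
- A tame cover of a $\mathcal C$-cover is a $\mathcal C$-cover, and so is a $\mathcal C$-cover of a tame cover.
- Galois covers of degree prime to $p$ are tame, as are covers that extend to étale covers of a proper model.
- A Galois cover whose group has abelian Sylow $p$-subgroups is an $\mathrm{Ab}$-cover.

The aim of this section is a form of resolution of nonsingularities (cf. [Tamagawa], [Lepage], [Mochizuki-Tsujimura]) which uses only $\mathrm{Ab}$-covers. The use of $\mu_{p^n}$-torsors whose logarithmic differential has a zero is due to Lepage. Our treatment of bad reduction follows his ideas and those of Mochizuki and Tsujimura. We cannot reduce to that case by a preliminary wild cover, so good reduction needs a separate argument.

**Lemma 2.1.** *Let $f$ be a non-constant invertible analytic function near $a\in X(\overline k)$, with $df(a)=0$. Every neighbourhood of $a$ contains a closed disc $\mathbb D\ni a$ such that, for large $n$, no connected component of the cover $y^{p^n}=f$ of $\mathbb D$ is a closed disc.*

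*Proof.* After scaling $f$, there is an analytic coordinate $t$ at $a$ with $f=1+t^d$ and $d\geq 2$. Take $\mathbb D=\{|t|\le r\}$, with $r\in|\Omega^\times|$ small and $r<1$. The components of the cover are all isomorphic. Suppose that the one containing $b=(t=0,\,y=1)$ is a closed unit disc, with coordinate $u$ vanishing at $b$. Its supremum norm $\|\cdot\|$ is multiplicative, with $\|t\|=r$ and $\|y\|=1$.

Let $\zeta\neq1$ be a $d$-th root of unity. The automorphism $\sigma(t,y)=(\zeta t,y)$ preserves this component and fixes every zero of $t$. These zeros are simple. Hence $(\sigma^*u-u)/t$ is analytic, of norm at most $1/r$. Its value at $b$ is $(\zeta-1)\frac{du}{dt}(b)$, so
$$\|dt/du\|\ge r\,|\zeta-1|.$$
On the other hand, differentiating $y^{p^n}=1+t^d$ and using $\|dy/du\|\le1$ gives
$$|d|\,r^{d-1}\,\|dt/du\|\le|p|^n.$$
The two inequalities are incompatible for large $n$. $\square$

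We shall use the following theorem ([Raynaud], Théorème 4.3.1).

**(2.1)** *Let $C$ be a smooth proper connected curve of genus at least $2$ over $\overline F$. For every sufficiently large prime $\ell$, there is a connected étale $\mathbb Z/\ell$-cover $C'\to C$ such that the cokernel of $\operatorname{Jac}(C)\to\operatorname{Jac}(C')$ is ordinary.*

In genus $1$ the conclusion holds trivially.

**Proposition 2.2.** *Let $a\in X(\overline k)$, and let $B$ be a neighbourhood of $a$ in $X^{\mathrm{an}}$. There exist a closed disc $\mathbb D$ with $a\in\mathbb D\subset B$, and a connected étale Galois $\mathrm{Ab}$-cover $Z_a\to\overline X$, with the following property. In any connected étale Galois cover of $\overline X$ dominating $Z_a$, no connected component of the inverse image of $\mathbb D$ is a closed disc.*

*Proof.* We will find a function $f$ as in Lemma 2.1, on a disc $B_0\ni a$, such that:

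$(*)$ for every $n$, the cover $y^{p^n}=f$ of $B_0$ is a union of components of the restriction to $B_0$ of an étale $\mathrm{Ab}$-cover of $\overline X$.

This suffices. Take $\mathbb D\subset B\cap B_0$ and $n$ as in Lemma 2.1, and let $Z_a$ be the Galois closure of the cover in $(*)$. In a Galois cover dominating $Z_a$, if one component above $\mathbb D$ is a closed disc, then all are. The quotient of a closed disc by a finite group is a closed disc, with coordinate the product of the conjugates of a coordinate. This would contradict Lemma 2.1.

To prove $(*)$ we may enlarge $k$, and replace $X$ by a tame étale cover and $a$ by a point above it. In particular, we may assume that $X$ has a stable model $\mathcal X$.

*Step 1: a cyclic cover with ordinary new part.* Choose a large prime $\ell\ne p$. On each normalised component of $\mathcal X_{\overline F}$ of positive genus take a cover as in (2.1), and on the rational components take the trivial torsor. Glue these at the nodes to a connected $\mathbb Z/\ell$-torsor. This is possible also when all components are rational, since the dual graph then has a cycle. After enlarging $k$, lift the torsor to an étale cover $\mathcal Y\to\mathcal X$. Put
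$$\varepsilon=1-\frac1\ell\sum_{\sigma\in\mathbb Z/\ell}\sigma\in\mathbb Z_p[\mathbb Z/\ell].$$
The space $\varepsilon H^1(\mathcal Y_{\overline F},\mathcal O)$ has dimension $h=(\ell-1)(g-1)$. Frobenius is bijective on it, since it is bijective on the contributions of the dual graph and of the normalisation.

Suppose that $\mathcal X_{\overline F}$ has $\delta>0$ nodes and $\delta_0$ rational components. Stability gives $2\delta\ge3\delta_0$. So the first Betti number of the dual graph increases, from $\mathcal X$ to $\mathcal Y$, by $(\ell-1)(\delta-\delta_0)>0$.

Replacing $\mathcal X$ by $\mathcal Y$, we may therefore assume one of the following.

- (I) The dual graph of $\mathcal X_{\overline F}$ contains a cycle.
- (II) The model $\mathcal X$ is smooth, and $\mathcal X_{\overline F}$ has $p$-rank $\gamma\ge2$.

Now perform the construction once more, and keep the notation $\mathcal Y\to\mathcal X$, $\varepsilon$, $h$. Enlarge $k$ so that a point $b$ above $a$ is rational and $G_F$ acts trivially on both dual graphs.

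*Step 2: characters of formal tori.* Let $(\mathcal X_i,a_i)\to(\mathcal X,a)$ be a pointed étale cover over $\mathcal O_k$ which is geometrically connected and geometrically Galois, of $p$-power degree $d_i$. The index $i=0$ denotes the trivial cover. Put $\mathcal Y_i=\mathcal Y\times_{\mathcal X}\mathcal X_i$, with generic fibre $Y_i$ and rational point $b_i=(b,a_i)$. Put
$$W_i=\varepsilon H^0(\mathcal Y_{i,\overline F},\omega),$$
where $\omega$ is the dualising sheaf. Then $\dim W_i=hd_i$, and $W_0$ is the space of invariants of the Galois $p$-group in $W_i$.

The Cartier operator is injective on $W_0$, by Step 1 and duality. It is therefore injective on $W_i$, since a non-zero kernel would contain a non-zero invariant vector.

Let $\widehat J_i$ be the formal group of $\operatorname{Pic}^0_{\mathcal Y_i/\mathcal O_k}$. By the above, its direct factor $\varepsilon\widehat J_i$ is of multiplicative type. Let $\breve k$ be the completion of $k^{\mathrm{nr}}$, with ring of integers $\breve{\mathcal O}$ and Frobenius $\phi$. Then $\varepsilon\widehat J_i$ is isomorphic over $\breve{\mathcal O}$ to $\widehat{\mathbb G}_m^{hd_i}$. So
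$$\Lambda_i=\operatorname{Hom}_{\breve{\mathcal O}}(\varepsilon\widehat J_i,\widehat{\mathbb G}_m)$$
is free of rank $hd_i$ over $\mathbb Z_p$, and $\lambda\mapsto d\log\lambda$ gives
$$\Lambda_i\otimes_{\mathbb Z_p}\breve{\mathcal O}\cong\varepsilon H^0(\mathcal Y_i,\omega)\otimes_{\mathcal O_k}\breve{\mathcal O},\qquad\Lambda_i\otimes_{\mathbb Z_p}\overline F\cong W_i.\tag{2.2}$$

Let $B_0$ be an open disc around $a$ which lifts isomorphically to a disc around $b_i$, and whose lift is sent into $\widehat J_i$ by the Abel–Jacobi map based at $b_i$. Any small disc will do. In case (II) we take the residue disc of $a$, which works for all $i$ at once.

For $\lambda\in\Lambda_i$, let $f_\lambda$ be the pullback of $\lambda\circ\varepsilon$ to $B_0$. It is a unit with $f_\lambda(a)=1$, and $d\log f_\lambda$ is the restriction of the differential given by (2.2). In particular $f_\lambda$ is non-constant if $\lambda\ne0$. Fix a local parameter $t\in K$ at $a$, which in case (II) is a coordinate of the residue disc. The map
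$$\partial:\Lambda_i\to\breve k,\qquad\lambda\mapsto\frac{df_\lambda}{dt}(a),$$
is $\mathbb Z_p$-linear and commutes with $\phi$.

Each $f_\lambda$ satisfies $(*)$. Indeed, the character $\lambda\circ\varepsilon:\widehat J_i[p^n]\to\mu_{p^n}$ extends to the group $\operatorname{Jac}(Y_i)[p^n](\Omega)$. Push out the isogeny $[p^n]$ of $\operatorname{Jac}(Y_i)$ along such an extension, and pull back to $\overline Y_i$. This gives an étale $\mu_{p^n}$-torsor which restricts to $y^{p^n}=f_\lambda$ on the lift of $B_0$. It is an $\mathrm{Ab}$-cover of $\overline X$, because $\overline Y_i\to\overline X$ is tame.

*Step 3: case (I).* Let $\mathcal X_i$ be given by a connected cyclic covering of degree $p^i$ of the dual graph. It is defined over $\mathcal O_k$, the point $a$ lifts to a rational point, and $G_F$ acts trivially on the dual graph $\mathcal G_i$ of $\mathcal Y_i$.

Restriction to the toric part of the special fibre gives a $\phi$-equivariant surjection $\Lambda_i\to\varepsilon H_1(\mathcal G_i,\mathbb Z_p)$. The target has trivial action, and its rank is $p^i(\ell-1)(\delta-\delta_0)\ge p^i$. So the cokernel of $\phi-1$ on $\Lambda_i$, and hence its kernel, has rank at least $p^i$. The map $\partial$ sends this kernel into $k$. When $p^i>[k:\mathbb Q_p]$ there is thus a $\lambda\neq0$ with $\partial\lambda=0$, and we take $f=f_\lambda$.

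*Step 4: case (II).* The maximal pro-$p$ quotient $\Gamma$ of $\pi_1(\mathcal X_{\overline F},a)$ is free of rank $\gamma$, and $\phi$ acts on it. Let the $\mathcal X_i$ correspond to a decreasing basis $\Gamma_i$ of characteristic open subgroups, with $\Gamma_0=\Gamma$.

The norm maps of jacobians induce maps $\Lambda_i\to\Lambda_j$ for $i\le j$. They preserve $f_\lambda$, and correspond under (2.2) to pullback of differentials. Hence they are injective modulo $p$, and $(\Lambda_i/p)^\Gamma=\Lambda_0/p$.

Dualise over $\mathbb Z_p$. The maps $\Lambda_j^*\to\Lambda_i^*$ are surjective. By Nakayama's lemma, any lift of a basis of $\Lambda_0^*$ generates $\Lambda_i^*$ over $\mathbb Z_p[\Gamma/\Gamma_i]$. It is a basis, because $\Lambda_i^*$ has $\mathbb Z_p$-rank $hd_i$. Therefore
$$\mathcal T=\varprojlim\Lambda_i^*$$
is free of rank $h$ over $\mathbb Z_p[[\Gamma]]$. Its continuous dual $\Lambda=\operatorname{Hom}(\mathcal T,\mathbb Z_p)$ is the $p$-adic completion of $\bigcup_i\Lambda_i$.

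The functions $f_\lambda$ lie in $1+t\breve{\mathcal O}[[t]]$, where any product $\prod_n g_n^{p^n}$ converges coefficientwise. So $\lambda\mapsto f_\lambda$ and $\partial$ extend by continuity to $\Lambda$. Every $f_\lambda$ with $\lambda\in\Lambda$ still satisfies $(*)$, since $\lambda$ is congruent modulo $p^n\Lambda$ to an element of some $\Lambda_i$.

If $\lambda\notin p\Lambda$, then $d\log f_\lambda\not\equiv0\pmod\varpi$. This follows from (2.2), because $\mathcal Y_{i,\overline F}$ is irreducible. Hence $f_\lambda$ is non-constant for every $\lambda\neq0$. It remains to show that $\partial:\Lambda\to\breve k$ is not injective.

Let $\mathfrak a$ be the augmentation ideal of $\mathbb Z_p[[\Gamma]]$. As $\Gamma$ and $\mathcal T$ are free, there are $\phi$-equivariant isomorphisms
$$\mathfrak a^j\mathcal T/\mathfrak a^{j+1}\mathcal T\cong(\Gamma^{\mathrm{ab}})^{\otimes j}\otimes\Lambda_0^*.$$
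So $\Lambda[n]=(\mathcal T/\mathfrak a^{n+1}\mathcal T)^*\subset\Lambda$ has rank at least $\gamma^n$.

The powers of $\phi^{\otimes j}$ are symmetric tensors in $\operatorname{End}(\Gamma^{\mathrm{ab}}\otimes\mathbb Q_p)^{\otimes j}$, and such tensors span a space of dimension at most $(j+1)^{\gamma^2}$. The minimal polynomial of $\phi$ on the $j$-th graded piece thus has degree at most $h^2(j+1)^{\gamma^2}$. Consequently $\Lambda[n]$ is killed by $Q(\phi)$, for a non-zero $Q\in\mathbb Q_p[T]$ of degree at most $h^2(n+1)^{\gamma^2+1}$.

The solutions in $\breve k$ of the linear difference equation $Q(\phi)y=0$ form a vector space of dimension at most $\deg Q$ over the fixed field $k$ of $\phi$. So $\partial(\Lambda[n])$ has rank at most
$$[k:\mathbb Q_p]\,h^2(n+1)^{\gamma^2+1}.$$
Since $\gamma\ge2$, this is less than $\gamma^n$ for large $n$. $\square$

## §3. Removal of branch points

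We now imitate a branched $\mathcal C$-cover, away from its branch points, by an étale $\mathcal C$-cover. Without the control of wild inertia, this patching step and Corollary 3.3 are due to [OpenAI].

We use the following standard facts (cf. [Baker-Payne-Rabinoff], [Coleman-McMurdy], §2, and [Berkovich], §6.3). Let $Z\to Y$ be a cover, and let $B=\{|t|<1\}$ be an open disc inside a larger disc of $Y^{\mathrm{an}}$.

- For $\rho$ close to $1$, the inverse image of $\{\rho<|t|<1\}$ is a disjoint union of open annuli.
- Each component $V$ of the inverse image of $B$ becomes a smooth proper curve $\widehat V$ when an open disc is glued along each of these annuli lying in $V$.
- A Galois cover of degree prime to $p$ of an open disc, branched at most at the centre $u=0$, is a disjoint union of copies of a Kummer cover $z^e=u$.

**Lemma 3.1.** *Let $Y$ be a smooth proper connected $\overline k$-curve, and $Y^{\mathrm{an}}=U_0\cup U_1\cup\dots\cup U_r$ an open covering with $U_1,\dots,U_r$ disjoint. Let $T_i\to U_i$ be finite covers by smooth curves, each of constant degree, branched only at finitely many points of $Y(\overline k)$. Suppose that, over each component of $U_0\cap U_i$ with $i\geq1$, both $T_0$ and $T_i$ are disjoint unions of copies of the same connected cover. Then there is a cover of $Y$ whose restriction to each $U_i$ is a disjoint union of copies of $T_i$.*

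*Proof.* Replace the $T_i$ by disjoint unions of copies so that all the degrees agree. They are then isomorphic on the overlaps, and there are no triple overlaps, so they glue. The result is algebraic by GAGA. It descends to $\overline k$ because its branch locus does. $\square$

**Proposition 3.2.** *Let $Y\to\overline X$ be a connected étale Galois $\mathcal C$-cover. Let $T\to Y$ be a Galois cover, possibly disconnected, which is a $\mathcal C$-cover of $\overline X$. Let $\Phi\subset Y^{\mathrm{an}}$ be a closed subset containing no branch point of $T$. Then there is a connected étale Galois $\mathcal C$-cover $W\to\overline X$, dominating $Y$, such that $T\times_YW\to W$ is split over the inverse image of a neighbourhood of $\Phi$.*

*Proof.* Let $a_i$ be the branch points, with ramification indices $e_i$. Choose local parameters $t_i\in\overline k(Y)$, and disjoint small discs $B_i=\{|t_i|<1\}$ around the $a_i$, with three properties. They avoid $\Phi$. They map isomorphically to discs of $X^{\mathrm{an}}$. Over $B_i$, the cover $T$ is a union of copies of $z^{e_i}=t_i$.

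*Step 1: making the indices prime to $p$.* Fix a prime $\ell\ne p$ and a primitive $\ell$-th root of unity $\zeta$. In the group $(\mathbb Z[\zeta]/e_i)\rtimes\mu_\ell$, the elements $(0,\zeta)$ and $(1,\zeta^{-1})$ have order $\ell$, and their product has order $e_i$. They define a Galois cover $R_i\to\mathbb P^1_{\overline k}$ with abelian Sylow $p$-subgroup. Its ramification index is $e_i$ at $\infty$, and $\ell$ at its two other branch points.

After rescaling the coordinate $t$ of $\mathbb P^1$, the cover $R_i$ is a union of copies of $z^{e_i}=t$ over $\{|t|>\rho\}$, for some $\rho<1$. Identify $\{|t|<1\}$ with $B_i$. Apply Lemma 3.1 to $R_i$ on $B_i$, and to $T$ on the complement of the discs $\{|t_i|\le\rho\}$.

We obtain a cover $T'\to Y$ which maps to $T$ over a neighbourhood of $\Phi$. It is a $\mathcal C$-cover of $\overline X$, since this is a local condition and $\mathrm{Ab}\subset\mathcal C$. Its branch points avoid $\Phi$, and near each of them it is a union of copies of one Kummer cover of degree $\ell$. We choose anew the $a_i$, $t_i$ and $B_i$ as above, now for $T'$.

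*Step 2: removing the branch points.* By Proposition 2.2, there are closed discs $\mathbb D_i\subset B_i$ and a connected étale Galois $\mathcal C$-cover $Z\to\overline X$, dominating $Y$, such that no component of $Z^{\mathrm{an}}$ above any $\mathbb D_i$ is a closed disc. Choose $\rho$ close to $1$, as in the facts recalled above.

Let $V\subset Z^{\mathrm{an}}$ be a component above $B_i$. Let $A_1,\dots,A_n\subset V$ be the annuli above $\{\rho<|t_i|<1\}$, and $\infty_1,\dots,\infty_n\in\widehat V$ the centres of the added discs. Then $n\ge2$, or $\widehat V$ has positive genus. Otherwise $V$ would be an open disc, and the inverse image of $\mathbb D_i$ under the finite map $V\to B_i$ would be a union of closed discs.

Since $Z\to Y$ is Galois, the $A_j$ all have the same degree $d$ over their image. So $T'\times_YZ$ is, over every $A_j$, a union of copies of the Kummer cover of degree $e=\ell/\gcd(\ell,d)$.

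There is a Galois cover of $\widehat V$, of degree prime to $p$, which has index exactly $e$ at every $\infty_j$ and is étale elsewhere. To see this, use the standard presentation of the fundamental group of the punctured curve. If $n\ge2$, send the inertia generators to the basis vectors of $(\mathbb Z/e)^n$ modulo the diagonal. If $n=1$, send the generators of one handle to the generators of the Heisenberg group over $\mathbb Z/e$, whose commutator has order $e$.

The restriction of this cover to $V$ is étale. Over each $A_j$ it is a union of Kummer covers of degree $e$. Apply Lemma 3.1 on $Z$ to these covers of the various $V$, and to $T'\times_YZ$ above the complement of the discs $\{|t_i|\le\rho\}$.

The result is an étale cover of $Z$. Locally it is either a union of copies of $T'\times_YZ$ or a tame cover of $Z$, so it is a $\mathcal C$-cover of $\overline X$. It maps to $T$ above a neighbourhood of $\Phi$. Let $W$ be the Galois closure over $\overline X$ of one of its components. As $T\to Y$ is Galois, a map from $W$ to $T$ splits the pullback. $\square$

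**Corollary 3.3.** *For every norm $v$ on $\overline K$, the image of $D_v$ in $G_K^{\mathcal C}$ maps isomorphically onto its image in $\Pi^{\mathcal C}$.*

*Proof.* Let $x\in X^{\mathrm{an}}$ be the point below $v$, and let $\sigma\in D_v$ be trivial in $\Pi^{\mathcal C}$. Then $\sigma\in G_{\mathcal H(x)}$. Given a Galois $\mathcal C$-cover $T\to\overline X$, apply Proposition 3.2 with $Y=\overline X$ and $\Phi=\{x\}$. The element $\sigma$ acts trivially on the geometric fibre of $W$ at $x$, and hence on that of $T$. So $\sigma$ is trivial in $G_K^{\mathcal C}$. $\square$

## §4. The fixed point of a section

We prove for $\Pi^{\mathcal C}$ an analogue of the localisation theorem of [Pop-Stix]. Fix a section $s:G_k\to\Pi^{\mathcal C}$ and an odd prime $\ell\neq p$.

Let $N$ be an open subgroup of $\operatorname{Ker}(\Pi^{\mathcal C}\to G_k)$ which is normal in $\Pi^{\mathcal C}$. The subgroup $N\cdot s(G_k)$ defines a geometrically connected étale cover $Y\to X$, which we call a **neighbourhood** of $s$. The curves $\overline Y$ are cofinal among the connected étale $\mathcal C$-covers of $\overline X$. The group $\Pi^{\mathcal C}$ acts continuously on the compact space
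$$\widetilde X^{\mathrm{an}}=\varprojlim Y^{\mathrm{an}}.$$
We let $G_k$ act through $s$. On each $Y^{\mathrm{an}}$ this is the usual Galois action.

The argument for the first lemma comes from [Stix].

**Lemma 4.1.** *A Sylow $\ell$-subgroup of $G_k$ has a fixed point in $\widetilde X^{\mathrm{an}}$.*

*Proof.* Let $Y$ be a neighbourhood, with jacobian $J_Y$. By theorems of Roquette and Lichtenbaum (cf. [Lichtenbaum]), the image of the obstruction map $J_Y(k)\to\operatorname{Br}(k)$ has order the period of $Y$, and the index of $Y$ divides twice the period.

Abelian étale covers of $\overline Y$ of $\ell$-power degree are $\mathcal C$-covers of $\overline X$. So $s$ splits the geometrically abelian pro-$\ell$ fundamental group of $Y$. By Lemma 1.1, the differential
$$J_Y(k)[\ell^n]=H^1(\overline Y,\mu_{\ell^n})^{G_k}\to H^2(G_k,\mu_{\ell^n})$$
vanishes for all $n$. This differential is the restriction of the obstruction map. Since $J_Y(k)$ is the product of a finite group and a pro-$p$ group, the period is prime to $\ell$, and so is the index.

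Thus $Y$ has a closed point of degree prime to $\ell$, and the Sylow subgroup fixes a point of $Y(\overline k)$. Its fixed loci in the spaces $Y^{\mathrm{an}}$ are therefore non-empty and compact, and so is their inverse limit. $\square$

**Lemma 4.2.** *A closed subgroup $\Sigma\cong\mathbb Z_\ell$ of $G_k$ has at most one fixed point in $\widetilde X^{\mathrm{an}}$.*

*Proof.* Let $(x_Y)$ and $(x'_Y)$ be fixed points. Write $\Phi_Y\subset Y^{\mathrm{an}}$ for the fixed locus of $\Sigma$.

*Step 1: $x_Y$ and $x'_Y$ lie in the same connected component of $\Phi_Y$.* Let $\mathcal G$ be the stable skeleton of $Y^{\mathrm{an}}$, and let $y,y'\in\mathcal G$ be the retractions of $x_Y,x'_Y$. The arcs from $x_Y$ to $y$ and from $x'_Y$ to $y'$ are stable under $\Sigma$. They are fixed pointwise, since a compact group acting on an interval and fixing its ends acts trivially. Make $y$ and $y'$ vertices of $\mathcal G$. The group $\Sigma$ acts on $\mathcal G$ through a finite $\ell$-group, without inversions.

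The covering $\mathcal G'\to\mathcal G$ with group $H_1(\mathcal G,\mathbb F_\ell)$ is canonical and defines a tame cover of $\overline Y$. So $\mathcal G'$ is the skeleton of a neighbourhood $Y'$. Join the retractions of $x_{Y'}$ and $x'_{Y'}$ by a path in $\mathcal G'$. Its image is a chain $\theta\in C_1(\mathcal G,\mathbb F_\ell)$ with boundary $y'-y$. Loops in $\mathcal G'$ have zero image, so $\theta$ does not depend on the path. Hence $\theta$ is $\Sigma$-invariant.

Let $S$ be the set of vertices of the component of $\mathcal G^\Sigma$ containing $y$. The sum over $S$ of the coefficients of the boundary of $\theta$ is a signed sum of the coefficients of $\theta$ on the edges leaving $S$. No such edge is fixed, so these edges fall into orbits of size divisible by $\ell$. The sum is therefore zero, which forces $y'\in S$.

*Step 2: separation.* Suppose that $x_Y\neq x'_Y$ for some $Y$. Let $k_0$ be the fixed field of $\Sigma$. It contains $\mu_\ell$, and it has an element $c$ which is not an $\ell$-th power.

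The two points are fixed by $\Sigma$, so they induce different seminorms on the ring of a suitable affine open subset of $Y_{k_0}$. Take a function on which the seminorms differ, raise it to a power, and scale it. After possibly exchanging the points, we obtain $u\in k_0(Y)$ with
$$|u(x_Y)|^\ell<|c|<|u(x'_Y)|^\ell.$$

Let $T\to Y_{k_0}$ be the normalised cover $z^\ell=c+u^\ell$. Its branch points are zeros of $c+u^\ell$. These are not $k_0$-rational, so they avoid $\Phi_Y$.

The $\ell$ points of $T^{\mathrm{an}}$ above $x_Y$ are distinguished by the residue of $z/c^{1/\ell}$ in $\mu_\ell$, so $\Sigma$ permutes them transitively. Those above $x'_Y$ are distinguished by the residue of $z/u$, so $\Sigma$ fixes each of them.

By Proposition 3.2, there is a neighbourhood $Y'\to Y$ such that $(T\times_YY')^{\mathrm{an}}$ is a trivial covering over $\Phi_{Y'}$. The permutation that a generator of $\Sigma$ induces on the sheets is locally constant on $\Phi_{Y'}$. It is non-trivial at $x_{Y'}$ and trivial at $x'_{Y'}$. This contradicts Step 1. $\square$

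**Lemma 4.3.** *Let a profinite group $G$ act on a set, with closed stabilisers. Suppose that a Sylow subgroup $S$ fixes a point $x$, and that no open subgroup of $S$ fixes another point. Then $G$ fixes $x$.*

*Proof.* Let $N$ be an open normal subgroup of $G$. The normaliser of $N\cap S$ fixes $x$. By the Frattini argument, it surjects onto $G/N$. So the stabiliser of $x$ is dense. $\square$

**Proposition 4.4.** *The group $s(G_k)$ has exactly one fixed point in $\widetilde X^{\mathrm{an}}$. Consequently:*

*(i) distinct points of $X(k)$ give non-conjugate sections of $\Pi^{\mathcal C}$;*

*(ii) if $s$ is non-geometric, then for some norm $v$ it lifts to a section $G_k\to G_K^{\mathcal C}$ with values in the image of $D_v$.*

*Proof.* Every open subgroup of a Sylow $\ell$-subgroup of $G_k$ contains a copy of $\mathbb Z_\ell$. So the first assertion follows from Lemmas 4.1, 4.2 and 4.3.

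The sections arising from $a\in X(k)$ are exactly those which fix a point above $a$. This gives (i).

For (ii), let $x\in X^{\mathrm{an}}$ be the image of the fixed point. It is fixed by $G_k$. If $x\in X(\overline k)$, then $x\in X(k)$ and $s$ is geometric. Otherwise the fixed point is a norm on the union of the fields $\overline k(Y)$, and $s(G_k)$ lies in its decomposition group. Extend it to a norm $v$ on $\overline K$, and apply Corollary 3.3. $\square$

## §5. Proof of Theorem A and Theorem C

It remains to analyse the sections described in Proposition 4.4 (ii).

**Proof of Theorem A.** By Proposition 1.2, (i) implies (iii), and (iii) clearly implies (ii).

The map $G_M\to\Pi^{\mathrm{wab}}$ kills $[P_v,P_v]$, so (i) implies (iv) by Proposition 1.3. There are at most $2^{\aleph_0}$ sections in all, because $G_k$ and $\pi_1(X)$ are topologically finitely generated. Clearly (iv) implies (ii).

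It remains to prove that (ii) implies (i). By Remark 0.2 (i) we may assume that $X(k)=\emptyset$. Proposition 4.4 then gives a norm $v$ and a section $s$ of the image of $D_v$ in $G_K^{\mathrm{Ab}}$. Put $H=H_v$. As $D_v\to G_k$ is surjective, $k$ is algebraically closed in $H$.

*Step 1: the Brauer group injects.* Let $K'\subset\overline K$ be the field fixed by all the geometric wild inertia groups. It is Galois over $K$ and contains $\overline k$. The Galois group over $K$ of its maximal abelian extension $K'^{\mathrm{ab}}$ is a quotient of $G_K^{\mathrm{Ab}}$.

Put $L=HK'$. This is the henselisation of $K'$ at a valuation of rank one, so $K'$ is dense in $L$. Kummer theory then gives $L^{\mathrm{ab}}=LK'^{\mathrm{ab}}$. Thus $s$ induces a section of $\operatorname{Gal}(L^{\mathrm{ab}}/H)\to G_k$.

Let $M=L^{s(G_k)}$. Then $L=M\overline k$, and we identify $\operatorname{Gal}(L/M)$ with $G_k$. By Lemma 1.1,
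$$\alpha_q\neq0\ \text{ in }\operatorname{Br}(M)\quad\text{for every prime }q.\tag{5.1}$$

Let $\xi\in\mathcal X_s$ be the centre of $v$. By Hensel's lemma, $F$ is algebraically closed in the residue field of $\xi$.

*Step 2: the centre is a closed point.* Then $\xi$ is $F$-rational. Suppose that a prime $q$ divides the multiplicities of all the components through $\xi$. Then $\varpi$ is a $q$-th power times a unit $u$ of the henselian local ring at $\xi$. This ring maps to $H$ and has trivial Brauer group. So $\alpha_q=(\chi_q,u)$ vanishes over $H$, contradicting (5.1).

Hence either two components of coprime multiplicities meet at $\xi$, or $\xi$ lies on a single component, of multiplicity $1$. In the second case that component is smooth and has an $F$-point, so it is geometrically irreducible. In both cases $(\dagger)$ holds.

From now on, $\xi$ is the generic point of a component $C$, which is geometrically irreducible. We may assume that its multiplicity $m$ exceeds $1$. The residue field $\kappa$ of $L$ is algebraic over $F(C)$ and contains $\overline F$. The group $G_k$ acts on $\kappa$ and on its set of places, that is, its non-trivial valuations.

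*Step 3: an element of $G_k$ with non-trivial image in $G_F$ fixes at most one place of $\kappa$.* This is a variant of F. K. Schmidt's argument on fields with two henselian valuations. The closed subgroup generated by such an element contains, for some prime $q$, a subgroup $\Sigma\cong\mathbb Z_q$ which injects into $G_F$. Suppose that $\Sigma$ fixes two places $w\ne w'$.

There is a connected, tamely ramified Galois cover $B\to\mathbb P^1_{\overline F}$ of degree divisible by $q$. For $q\neq p$, take a Kummer cover. For $q=p$, take a cyclic cover of degree prime to $p$ and genus at least $2$, then a cover as in (2.1), then a connected étale $\mathbb Z/p$-cover, and pass to the Galois closure.

The cover $B$ and its automorphisms are defined over a finite field $F_0\supset F$. By [Grothendieck], Exposé XIII, it lifts to a Galois cover $\mathcal B\to\mathbb P^1$ of smooth curves over the Witt ring of $F_0$. The generic fibre of this lift is tame in the sense of §2. Indeed, the inertia group of a norm lies in the inertia group of its centre on $B$, which has order prime to $p$.

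Hence the fibre of $\mathcal B$ over any non-constant element of $K'$ is split over $K'$. Reducing at $v$, we see that *the fibre of $B$ over any non-constant element of $\kappa$ is split over $\kappa$*.

Shrink $\Sigma$ so that it fixes $F_0$, and put $F'=\overline F^{\Sigma}$. Apply the Chebotarev density theorem over a large finite subfield $F''\subset F'$ with $[F':F'']$ prime to $q$. It gives unbranched points $y,y'\in\mathbb A^1(F'')$ whose Frobenius elements have orders $1$ and $q$. So $\Sigma$ acts trivially on $B_y(\overline F)$ and non-trivially on $B_{y'}(\overline F)$.

The places $w$ and $w'$ have distinct restrictions to $\kappa^\Sigma$. By weak approximation, some $f\in\kappa^\Sigma$ takes the value $y$ at $w$ and the value $y'$ at $w'$. Reduction at $w$ and at $w'$ gives $\Sigma$-equivariant bijections
$$B_y(\overline F)\ \xleftarrow{\sim}\ B_f(\kappa)\ \xrightarrow{\sim}\ B_{y'}(\overline F).$$
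This is a contradiction.

*Step 4: a fixed place.* Write $\varpi=u\tau^m$, where $\tau\in K$ is a uniformiser along $C$, and let $\overline u\in F(C)^\times$ be the residue of $u$. For a closed point $c\in C$, let $m_c$ be the multiplicity of the other component through $c$, or $0$ if there is none. Then
$$\operatorname{ord}_c(\overline u)\equiv m_c\pmod m.$$

Let $q$ be a prime dividing $m$, so that $\alpha_q=(\chi_q,u)$ over $K$. Let $S_q$ be a Sylow $q$-subgroup of $G_k$. Let $M_q=L^{S_q}$, with residue field $\kappa_q$. By (5.1) and a degree argument, $\alpha_q\neq0$ over $M_q$. By Hensel's lemma, $\beta=(\chi_q,\overline u)$ is then non-zero over $\kappa_q$.

For each finite subextension of $\kappa_q/F(C)$, the places at which $\beta$ is non-zero form a finite set. This set is non-empty, by the Hasse principle for Brauer groups of global fields. Taking the inverse limit, we find a place $w_0$ of $\kappa_q$ such that $\beta$ is non-zero over the henselisation at $w_0$. If $c_q\in C$ is the point below $w_0$, then $q\nmid\operatorname{ord}_{c_q}(\overline u)$, and so $q\nmid m_{c_q}$.

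Let $w_q$ be a place of $\kappa$ above $w_0$. We claim that $S_q$ fixes it. If not, its stabiliser lies in a normal subgroup $S'\subset S_q$ of index $q$. This subgroup contains the inertia group of $L/M_q$. So $M'=L^{S'}$ is unramified over $M_q$, and $w_0$ splits in its residue field $\kappa'$. In particular $\beta\ne0$ over $\kappa'$. But $M'/M_q$ is a constant extension of degree $q$, so it kills $\alpha_q$, by local class field theory. Hence $(\chi_q,u)=0$ over $M'$, and $\beta=0$ over $\kappa'$. This contradiction proves the claim.

By Step 3 and Lemma 4.3, the whole group $G_k$ fixes $w_q$. By Step 3 again, $w_q$ is the same place for all $q\mid m$. The point $c\in C$ below it is $F$-rational, since the corresponding point of $C(\overline F)$ is fixed by $G_F$. Moreover $m_c$ is prime to $m$. As $m>1$, we have $m_c\ne0$, so (b) holds at $c$.

This completes the proof of Theorem A. $\square$

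**Proof of Theorem C.** By Proposition 4.4, it suffices to show that no section $s:G_k\to G_K^{\mathcal C}$ takes values in the image of a group $D_v$. For the full group $G_K$ this follows from [Koenigsmann], and [Pop] treats a metabelian quotient. We give a direct argument, which needs only the group $U_3(\mathbb F_p)$ of upper unitriangular $3\times3$ matrices.

*Step 1: $U_3(\mathbb F_p)\in\mathcal C$.* Let $x,y$ be non-commuting elements of a group $Q\in\mathcal C$ killed by $p^n$, with $n\ge2$. Let $Q'\subset Q\times(\mathbb Z/p^n)^2$ be generated by $x'=(x,1,0)$ and $y'=(y,0,1)$. Its abelianisation is $(\mathbb Z/p^n)^2$, and $N=[Q',Q']$ is non-trivial.

The group $Q'/N^p[Q',N]$ lies in $\mathcal C$ and has order $p^{2n+1}$. It is therefore presented by the relations that $x'^{p^n}=y'^{p^n}=1$ and that $[x',y']$ is central of order $p$. So it surjects onto $U_3(\mathbb F_p)$.

*Step 2: evaluating functions at $s$.* Suppose that $s$ exists. Restricting it, we may assume that $k$ contains a primitive $p$-th root of unity $\zeta$. Write $|\cdot|$ for the norm $v$.

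The Kummer character $G_K\to\mathbb F_p$ of a function $f\in K^\times$ factors through $G_K^{\mathcal C}$. Composing it with $s$ defines a homomorphism
$$r:K^\times\to k^\times/k^{\times p}.$$
It is the natural map on $k^\times$, and it kills the functions which are $p$-th powers in $H_v$. In particular, $r(1+f)=1$ whenever $|f|<|\zeta-1|^p$.

For $f\neq0,1$, the Kummer characters of $f$ and $1-f$ have zero cup product. So they are the superdiagonal entries of a homomorphism $G_K\to U_3(\mathbb F_p)$. By Step 1, this homomorphism factors through $G_K^{\mathcal C}$. Composing it with $s$ gives, for the Hilbert symbol of $k$ written additively,
$$\big(r(f),r(1-f)\big)=0.\tag{5.2}$$

Choose $c\in k$ with $|c|=|\zeta-1|^p$, such that the $p$-th roots of $\delta=1-c$ generate the unramified extension of $k$ of degree $p$. Normalise the symbol so that $(\delta,y)=\operatorname{ord}_k(y)\bmod p$. Put
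$$\nu(f)=(\delta,r(f))\in\mathbb F_p.$$
Then $\nu:K^\times\to\mathbb F_p$ is a homomorphism, with $\nu(\varpi)=1$ and $\nu(c)=0$. It has the following two properties.

(α) *If $|u-1|<1$, then $\nu(u)=0$.* Indeed $|(1-cu)/\delta-1|<|c|$, so $r(1-cu)=\delta$. Now (5.2), with $f=1-cu$, gives $\nu(cu)=0$.

(β) *If $|c|<|a|<1$ and $r(1-a)=1$, then $\nu(a)=0$.* Indeed, $f=(1-a)/\delta$ has $r(f)=\delta^{-1}$, so (5.2) gives $\nu(1-f)=0$. Moreover $1-f=(a-c)/\delta=au$ with $|u-1|<1$, and (α) applies.

*Step 3: the contradiction.* The completion of $K$ at $v$ is an infinite extension of $k$. So its residue field is infinite, or its value group is dense. In either case there are infinitely many $w_i\in K$ with
$$|w_i|\le1,\qquad|w_i-w_j|^p>|\varpi|\quad(i\ne j).$$
The group $k^\times/k^{\times p}$ is finite, so $r(1-\varpi w_i^p)=r(1-\varpi w_j^p)$ for some $i\ne j$. Define $a$ by
$$1-a=\frac{1-\varpi w_i^p}{1-\varpi w_j^p},\qquad\text{so that}\qquad a=\frac{\varpi\,(w_i^p-w_j^p)}{1-\varpi w_j^p}.$$
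We have $|w_i^p-w_j^p-(w_i-w_j)^p|\le|p|<|w_i-w_j|^p$. Hence $a=\varpi(w_i-w_j)^pu$ with $|u-1|<1$, and (α) gives $\nu(a)=1$.

On the other hand, $r(1-a)=1$ and $1>|a|>|\varpi|^2\ge|c|$. So (β) gives $\nu(a)=0$. This contradiction completes the proof of Theorem C. $\square$
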